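\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\clS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\medskip\noindent[Step #1] \textit{#2}\par\smallskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Coefficients of evolution families]{Coefficients of evolution families and of odd univalent functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Taylor coefficients of the elements of any evolution family in the unit disk, and more generally of all bounded univalent functions, are $O(n^{-3/4-\delta})$ for some $\delta>0$. Thus the exponent conjectured by Carleson and Jones is a valid bound, but is not the true exponent. We also show that the integral means spectrum of these functions controls the level sets of arbitrary subharmonic functions, with no assumption on connectivity. Combining the two facts, we obtain the sharp order $n^{-1/2}$ in the problem of successive coefficients of odd univalent functions, Szeg\H o's conjecture for $m$-fold symmetric functions with $m\le8$, and an exponent below $1/4$ in Littlewood's problem on polynomials.
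\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Loewner theory and the coefficient problem}

Loewner's parametric method was designed to estimate coefficients in the class $\clS$ of univalent functions $f(z)=z+a_2z^2+\ldots$ in the unit disk $\D$. It deals with two kinds of objects, Loewner chains $(f_t)$ and evolution families $(\varphi_{s,t})$, linked by $f_t\circ\varphi_{s,t}=f_s$. Contreras, D\'{\i}az-Madrigal and Gumenyuk \cite{CDG} established this correspondence for the general evolution families of \cite{BCD}. They also found a dichotomy: the standard chain of an evolution family either exhausts the plane, as in the classical theory, or is uniformly bounded.

For classical chains the coefficient problem was solved by de Branges. Bounded chains, and all evolution families, consist of bounded univalent functions, and here even the order of the coefficients is unknown. The area theorem gives $O(n^{-1/2})$. Clunie and Pommerenke lowered the exponent slightly (see \cite[Chapter 5]{Pom}), and Hedenmalm and Shimorin \cite{HS} reached $-0.54$. Carleson and Jones \cite{CJ} conjectured that the optimal exponent is $-3/4$. Computer-assisted estimates for random snowflakes \cite{Bel,BS2} show that it is larger than $-0.77$.

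\subsection{Symmetric functions}

Two further problems concern unbounded functions. Hayman \cite{Hay} proved that $|a_{n+1}|-|a_n|$ is bounded in $\clS$. For odd functions $\sum c_nz^{2n+1}$ in $\clS$ the difference $|c_n|-|c_{n-1}|$ tends to zero. Goluzin obtained the rate $n^{-1/4}\log n$, and Lucas \cite{Luc} obtained $n^{1-\sqrt2}$, which V.~I.~Milin improved slightly. The function $z(1-z^4)^{-1/2}$ rules out anything better than $n^{-1/2}$. Whether this rate is correct is an old question; see \cite[Chapter 3]{Dur} and \cite[Chapter 6]{HL}.

Szeg\H o conjectured that $a_n=O(n^{2/m-1})$ for $m$-fold symmetric $f\in\clS$. This is classical for $m\le3$ and is due to Baernstein \cite{Bae} for $m=4$. Makarov and Pommerenke \cite{MP} related the conjecture to the problem for bounded functions. By their work and the lower bound just quoted, it fails for $m\ge9$.

\subsection{The integral means spectrum}

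Let $\clS(M):=\{f\in\clS:|f|\le M\}$.

\begin{definition}
For $q\in\R$, let $B(q)$ be the infimum of those $\beta\ge0$ for which
\[
\int_0^{2\pi}|f'(re^{i\theta})|^q\,d\theta\le C(q,\beta,M)\,(1-r)^{-\beta}
\]
for all $M\ge1$, all $f\in\clS(M)$ and all $r\in(0,1)$.
\end{definition}

The optimal exponent for the coefficients of bounded univalent functions is $B(1)-1$, see \cite{CJ}. Kraetzer \cite{Kra} conjectured that $B(q)=q^2/4$ for $|q|\le2$; we refer to \cite{Mak} for background. For negative $q$ there has been recent progress in preprints of OpenAI, which prove Brennan's conjecture $B(-2)=1$ \cite{OA1} and the inequality $B(-1)<1/4$ \cite{OA2}. The coefficient problems depend on positive $q$.

For $q>0$ it has long been expected that the same spectrum governs the Green functions of domains of arbitrary connectivity. Binder, Makarov and Smirnov \cite{BMS} proved a statement of this kind for polynomial Julia sets. A general result was announced by Binder and Jones, but we do not know of a published proof. The question is tied to Littlewood's problem \cite{Lit} of finding the best $\alpha$ such that $\int_\D|P'|(1+|P|^2)^{-1}dA=O(n^\alpha)$ for polynomials of degree $n$. Lewis and Wu \cite{LW} proved that $\alpha<1/2$, and Beliaev and Smirnov \cite{BS1} identified $\alpha$ with $B(1)$ by means of the announced result.

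\subsection{Main results}

\begin{theorem}\label{T1}
If $0<|q|<2$, then $B(q)<q^2/4$.
\end{theorem}

The next theorem removes all topological assumptions. Below, $dA$ denotes area measure.

\begin{theorem}\label{T2}
Let $0<q<2$ and $B(q)<\beta<1$. There is a constant $C=C(q,\beta)$ such that every subharmonic function $v:\D\to[0,1]$ satisfies
\begin{equation}\label{main}
\int_{\{|z|<1/2,\ 0<v<\varepsilon\}}|\nabla v|^{2-q}\,dA\le C\varepsilon^{1-\beta},\qquad\varepsilon>0.
\end{equation}
For $\beta<B(q)$ there is no such constant.
\end{theorem}

In particular, \eqref{main} holds for $q=1$ with some $\beta<1/4$. This leads to the following two theorems on coefficients.

\begin{theorem}\label{T3}
There are absolute constants $C,\delta>0$ with the following properties.
\begin{enumerate}
\item If $\varphi(z)=\sum a_nz^n$ is a univalent self-map of $\D$, in particular an element of an evolution family, then $|a_n|\le Cn^{-3/4-\delta}$ for all $n\ge1$.
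\item If $f(z)=\sum a_nz^n\in\clS$ is $m$-fold symmetric and $m\le8$, then $|a_n|\le Cn^{2/m-1}$ for all $n\ge1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T4}
There is an absolute constant $C$ such that every odd function $\sum_{n\ge0}c_nz^{2n+1}$ in $\clS$ satisfies
\[
\bigl||c_n|-|c_{n-1}|\bigr|\le Cn^{-1/2},\qquad n\ge1.
\]
The exponent $1/2$ is best possible.
\end{theorem}

Our proof of Theorem~\ref{T4} needs precisely the strict inequality $B(1)<1/4$. The gap comes from a compactness argument, so we give no numerical value for $\delta$, and the exact value of $B(1)$ remains open.

Two of the ideas used below are borrowed. The first is to count the maxima and saddles of $y^k/|F-\xi|$ and to integrate the count over $\xi$. As we recall it, this is the method of \cite{OA1,OA2} for negative exponents, and we claim no credit for it. What we add in Theorem~\ref{T1} is a truncation in $\xi$, which makes the count work for bounded functions and positive exponents. The second idea is to deform a polynomial holomorphically until its level sets become connected. It goes back to \cite{BH} and was applied to extremal problems in \cite{EH,BMS}.

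Theorem~\ref{T1} is proved in Section~\ref{S2} and Theorem~\ref{T2} in Section~\ref{S3}. In Section~\ref{S4} we deduce Theorem~\ref{T3} and, with the help of the Loewner equation, a more general form of Theorem~\ref{T4}. Section~\ref{S5} treats Littlewood's problem and harmonic measure. We use freely the Koebe growth and distortion theorems \cite{Pom} and the Beurling projection theorem \cite{GM}. The open disk with center $x$ and radius $r$ is denoted by $D(x,r)$.

\section{Bounded univalent functions and critical points}\label{S2}

Fix $q$ with $0<|q|<2$ and write
\[
\sigma:=2-q,\qquad k=k(\beta):=\frac{\beta+1-q}{\sigma},\qquad\text{so that}\quad(k-1)\sigma=\beta-1.
\]
Since $k(q^2/4)=\sigma/4\in(0,1)$, we can fix $\beta_1\in(0,q^2/4)$ such that $k$ stays in a compact subset of $(0,1)$ for $\beta\in[\beta_1,q^2/4]$. Only such $\beta$ are considered in this section. The constants $c,c_1,\ldots$ are positive and depend only on $q$, while $C$ may also depend on $M$.

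For a locally univalent function $F$ of $\zeta=x+iy$, $y>0$, put
\begin{equation}\label{jdef}
\begin{gathered}
N:=y\,F''/F',\\
j=j_F:=\bigl|k-\tfrac12-iN\bigr|^2-\tfrac14=k(k-1)+(2k-1)\Im N+|N|^2.
\end{gathered}
\end{equation}
This quantity is invariant under affine changes of $F$ and under the substitutions $\zeta=x_0+y_0\omega$ with $x_0\in\R$, $y_0>0$.

\begin{lemma}\label{nondeg}
If $F$ is univalent in $D(i,1)$, then $\int_{D(i,1/2)}|j_F|\,dA\ge c$.
\end{lemma}

\begin{proof}
By compactness of $\clS$ and of the range of $k$, it is enough to show that $j_F\not\equiv0$. Suppose that $j_F\equiv0$. Put $P:=F''/F'$, $P^*(\tau):=\overline{P(\bar\tau)}$ and $b:=k-\frac12$. Then
\[
\Bigl(b-\frac{\zeta-\tau}{2}P(\zeta)\Bigr)\Bigl(b+\frac{\zeta-\tau}{2}P^*(\tau)\Bigr)=\frac14
\]
for $\tau=\bar\zeta$, and hence for all $(\zeta,\tau)$ near $(i,-i)$. Fixing $\tau$, we see that $P$ is rational. So this is an identity between rational functions on $\C^2$. Taking $\tau=\zeta$ away from the poles gives $b^2=1/4$, contrary to $0<k<1$.
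\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $f\in\clS(M)$. Replacing $f$ by $f(\rho z)/\rho$ and letting $\rho\to1$ at the end, we may assume that $f$ is univalent in a neighborhood of $\overline\D$. Put
\begin{gather*}
F(\zeta):=f(e^{i\zeta}),\qquad\Pi:=(\R/2\pi\mathbb Z)\times(0,1),\\
d\nu:=|F'|^qy^{\beta-1}dx\,dy,\qquad I:=\nu(\Pi).
\end{gather*}
Note that $I<\infty$, because $\beta>0$. We shall find $\beta<q^2/4$, depending only on $q$, for which $I\le C$. The integral means of the subharmonic function $|f'|^q$ increase with the radius, so this implies $B(q)\le\beta$.

\step{1}{We have
\begin{equation}\label{parts}
\Bigl|\int_\Pi j\,d\nu-\Lambda I\Bigr|\le C,\qquad\text{where}\quad\Lambda:=\frac{(4\beta-q^2)(\beta+1-q)}{q^2\sigma^2}.
\end{equation}}

Let $m(y):=\int_0^{2\pi}|F'|^qdx$. Since $y\,\partial_y\log|F'|=-\Im N$ and $y^2\Delta|F'|^q=q^2|N|^2|F'|^q$, periodicity gives
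\[
ym'=-q\int_0^{2\pi}|F'|^q\Im N\,dx,\qquad y^2m''=q^2\int_0^{2\pi}|F'|^q|N|^2dx.
\]
Integrating by parts, we get
\begin{align*}
\int_0^1y^\beta m'\,dy&=m(1)-\beta I,\\
\int_0^1y^{\beta+1}m''\,dy&=m'(1)-(\beta+1)m(1)+\beta(\beta+1)I.
\end{align*}
The numbers $m(1)$ and $m'(1)$ are bounded on $\clS$. By \eqref{jdef}, the coefficient of $I$ in $\int j\,d\nu$ is
\[
k(k-1)+\frac{(2k-1)\beta}{q}+\frac{\beta(\beta+1)}{q^2}
=\frac{(2\beta+q-q^2)(2\beta-q)+\beta\sigma^2}{q^2\sigma^2}=\Lambda.
\]

\step{2}{Counting critical points.}

Fix a smooth function $\chi$ on $(0,\infty)$ with $\chi'>0>\chi''$, such that $\chi(y)=\log y$ for $y\le2$ and $\chi'(y)=e^{-2y}$ for large $y$. Then $h(z):=\chi(\log(1/|z|))$ is smooth in $\D$ and equals $\mathrm{const}-|z|^2/2$ near $0$. Moreover, $\Delta h<0$ in $\D$, and $h_z\ne0$ for $z\ne0$. For $\xi\in\C$ define
\[
u_\xi:=kh-\log|f-\xi|,\qquad G:=f-\frac{f'}{2kh_z},\qquad U:=kh-\log|f-G|.
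\]
The origin is not a critical point of $u_\xi$, and elsewhere
\begin{equation}\label{crit}
\partial_zu_\xi=\frac{kh_z}{f-\xi}\,(G-\xi).
\end{equation}
So the critical points of $u_\xi$ are the points of $G^{-1}(\xi)$, and $u_\xi=U$ there. By \eqref{crit}, at such a point the pair $(\partial_z^2u_\xi,\partial_z\partial_{\bar z}u_\xi)$ is a non-zero multiple of $(G_z,G_{\bar z})$. Let $J:=|G_z|^2-|G_{\bar z}|^2$. Since $\Delta u_\xi<0$, the point is a non-degenerate maximum if $J<0$ and a non-degenerate saddle if $J>0$.

Almost every $\xi$ is a regular value of $G$ and lies outside $f(\partial\D)$. Fix such a $\xi$. The set $G^{-1}(\xi)$ is finite, since $G\to\infty$ at $0$ and $G-f\to0$ at $\partial\D$. For a regular value $a$ of $u_\xi$, consider the compact set $\{u_\xi\ge a\}$, including the pole $f^{-1}(\xi)$ if there is one. By the minimum principle for superharmonic functions, its components are closed Jordan domains with smooth boundary. The gradient of $u_\xi$ has index $1$ at maxima and at the pole, and index $-1$ at saddles. The indices in each component add up to $1$.

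\emph{Since $f$ is univalent, there is at most one pole.} Hence the number of maxima minus the number of saddles in $\{u_\xi\ge a\}$ equals the number $n_\xi(a)$ of components which do not contain the pole. Integrating this equality against $\sigma e^{\sigma a}da$, we obtain
\begin{equation}\label{count}
-\sum_{G(z)=\xi}e^{\sigma U(z)}\operatorname{sgn}J(z)=\int_\R n_\xi(a)\,\sigma e^{\sigma a}\,da.
\end{equation}

We identify $\Pi$ with $\{1/e<|z|<1\}$ through $z=e^{i\zeta}$. There
\begin{equation}\label{Gform}
\begin{gathered}
G=F-\frac{iyF'}{k},\qquad G_\zeta=\frac{F'}{k}\Bigl(k-\frac12-iN\Bigr),\qquad G_{\bar\zeta}=\frac{F'}{2k},\\
e^U=\frac{ky^{k-1}}{|F'|},\qquad e^{\sigma U}J\,dA(z)=k^{-q}j\,d\nu.
\end{gathered}
\end{equation}

\step{3}{For $0<\eta<1/4$, let $\Pi_\eta:=\{\zeta\in\Pi:j(\zeta)\le-\eta\}$. There is $c(\eta)>0$, depending only on $q$ and $\eta$, such that the right-hand side of \eqref{count} is at least $c(\eta)\sum e^{\sigma U}$, the sum being taken over $G^{-1}(\xi)\cap\Pi_\eta$.}

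Let $\zeta_0=x_0+iy_0$ be a point of this set. The function
\[
\widetilde F(\omega):=\frac{F(x_0+y_0\omega)-F(\zeta_0)}{y_0F'(\zeta_0)}
\]
is univalent in $D(i,1)$, with $\widetilde F(i)=0$ and $\widetilde F'(i)=1$. In the variable $\omega$, the function $u_\xi$ differs by a constant from
\[
\widetilde u(\omega):=k\log\Im\omega-\log|\widetilde F(\omega)+i/k|.
\]
By the growth theorem, on a disk $D(i,c_1)$ this function has no pole and its third derivatives are uniformly bounded. By \eqref{crit} and \eqref{Gform}, at the point $i$ we have $\widetilde u_{\omega\bar\omega}=-k/4$ and $|\widetilde u_{\omega\omega}|=(k/4)\sqrt{1+4j(\zeta_0)}$. So the larger eigenvalue of the Hessian is
\[
-\frac k2\Bigl(1-\sqrt{1+4j(\zeta_0)}\Bigr)\le-k\eta.
\]
It follows that $\widetilde u$ is strictly concave on $D(i,c_2\eta)$ and is at most $\widetilde u(i)-c_3\eta^3$ on the boundary of this disk. Therefore, for $U(\zeta_0)-c_3\eta^3<a<U(\zeta_0)$, the component of $\{u_\xi\ge a\}$ containing $\zeta_0$ contains neither the pole nor any other critical point. Distinct points $\zeta_0$ thus give distinct components, and the claim holds with $c(\eta):=1-\exp(-\sigma c_3\eta^3)$.

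\step{4}{We have
\begin{equation}\label{key}
\int_\Pi j\,d\nu+c(\eta)\int_{\Pi_\eta}|j|\,d\nu\le C.
\end{equation}}

Here we use that $f$ is bounded. Cauchy's estimate gives $y|F'|\le M$, so $|G|\le R:=M+M/k$ on $\Pi$. We integrate \eqref{count} over the disk $|\xi|\le R$ only. The area formula and Step~3 yield
\[
-\int_{\{|G|\le R\}}e^{\sigma U}J\,dA\ge c(\eta)\int_{\Pi_\eta}e^{\sigma U}|J|\,dA.
\]
The integrals over $\Pi$ converge absolutely by \eqref{Gform}, because $j$ is bounded and $I<\infty$. On $\{|z|\le1/e\}$ we have $|f'|\ge c$ and $|h_z|\le C|z|$, so the condition $|G|\le R$ forces $|z|\ge1/C$. On $\{1/C\le|z|\le1/e\}$ the function $e^{\sigma U}|J|$ is bounded uniformly in $f$. Now \eqref{key} follows from \eqref{Gform}.

\step{5}{End of the proof.}

Cover $\Pi\cap\{y<1/2\}$ with bounded overlap by disks $D(\zeta_0,y_0/2)$, where $y_0=\Im\zeta_0\le1/2$. On each of them the density of $\nu$ is comparable to a constant, by the distortion theorem. Hence Lemma~\ref{nondeg} gives $\int_\Pi|j|\,d\nu\ge c_4I-C$, with $0<c_4<1$. On the other hand $\Lambda\le0$, so \eqref{parts} and \eqref{key} give
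\[
\int_\Pi|j|\,d\nu\le\int_\Pi j\,d\nu+2\eta I+2\int_{\Pi_\eta}|j|\,d\nu
\le\Bigl(2\eta+\frac{2|\Lambda|}{c(\eta)}\Bigr)I+\frac{C}{c(\eta)}.
\]
Take $\eta:=c_4/8$. Then take $\beta<q^2/4$ so close to $q^2/4$ that $2|\Lambda|/c(\eta)\le c_4/4$. Since $I$ is finite, we conclude that $I\le C$.
\end{proof}

\section{Lemniscates and subharmonic functions}\label{S3}

In this section $0<q<2$, $\sigma:=2-q$ and $B(q)<\beta<1$. Constants depend only on $q$ and $\beta$. Theorem~\ref{T2} will follow from an estimate for polynomials which is uniform in the degree.

\begin{proposition}\label{poly}
Let $P$ be a monic polynomial of degree $n\ge1$, let $u:=\frac1n\log|P|$, and let $0<\varepsilon\le1/3$. Then
\[
\Phi(P):=\int_{\{0<u<\varepsilon\}}|\nabla u|^\sigma\,dA\le C\varepsilon^{1-\beta}.
\]
\end{proposition}

\begin{proof}
We first reduce to the case of a connected lemniscate, and then compare its interior with its exterior.

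\step{1}{We may assume that all critical values of $P$ have modulus less than $e^{3n\varepsilon}$.}

Put $R:=e^{2n\varepsilon}$. For $\Re\lambda>0$ define
\[
\ell_\lambda(w):=w\quad(|w|\le R),\qquad\ell_\lambda(w):=w\,(|w|/R)^{\lambda-1}\quad(|w|\ge R).
\]
This is a quasiconformal homeomorphism of $\C$. The Beltrami coefficient of $\ell_\lambda\circ P$ is $\frac{\lambda-1}{\lambda+1}\mu$, where $\mu$ does not depend on $\lambda$, $|\mu|\le1$, and $\mu=0$ on $\{|P|<R\}$. By the Ahlfors--Bers theorem \cite{AB}, the quasiconformal homeomorphism $\phi_\lambda$ of $\C$ which has this coefficient and fixes $0$ and $1$ depends holomorphically on $\lambda$.

The map $P_\lambda:=\ell_\lambda\circ P\circ\phi_\lambda^{-1}$ is holomorphic and proper of degree $n$. So $P_\lambda(z)=b(\lambda)\prod_j(z-\phi_\lambda(z_j))$, where the $z_j$ are the zeros of $P$. Evaluating at $\phi_\lambda(z_*)$, where $P(z_*)\ne0$, we see that $b$ is holomorphic and has no zeros, and $b(1)=1$. We replace $\phi_\lambda$ by $b(\lambda)^{1/n}\phi_\lambda$. Then every $P_\lambda$ is monic, and $P_1=P$.

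On $\{|P|<R\}$ the map $\phi_\lambda$ is conformal, it is jointly holomorphic in $(\lambda,z)$, and $P_\lambda\circ\phi_\lambda=P$. Outside this set $|P_\lambda\circ\phi_\lambda|\ge R$. Hence
\[
\Phi(P_\lambda)=\int_{\{0<u<\varepsilon\}}|\nabla u|^\sigma|\phi_\lambda'|^q\,dA
\]
is a continuous subharmonic function of $\lambda$. It is bounded, by H\"older's inequality. Indeed, for every monic polynomial of degree $n$ we have $\int_{\{0<u<\varepsilon\}}|\nabla u|^2dA=2\pi\varepsilon$, and $\{u<\varepsilon\}$ is covered by $n$ disks of radius $e^\varepsilon$. The maximum principle for bounded subharmonic functions in a half-plane now gives
\[
\Phi(P)\le\sup_{\Re\lambda=\lambda_0}\Phi(P_\lambda),\qquad0<\lambda_0<1.
\]
The critical values of $P_\lambda$ are the images under $\ell_\lambda$ of those of $P$. If $\lambda_0$ is small, their moduli are less than $e^{3n\varepsilon}$ on the whole line $\Re\lambda=\lambda_0$. This proves the claim.

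\step{2}{The exterior of the lemniscate.}

By Step~1, $\Omega:=\{u<3\varepsilon\}$ is a Jordan domain with analytic boundary, and its closure has capacity $e^{3\varepsilon}\in[1,e]$. In particular, its diameter is at most $4e$. The function $g:=(u-3\varepsilon)_+$ is the Green function of the exterior with pole at infinity. Its Riesz measure is $\omega:=\frac1{2\pi}|\nabla u|\,ds$ on $\partial\Omega$.

Let $\Psi$ map $\{|\zeta|>1\}$ conformally onto the exterior, fixing $\infty$, and put $d(w):=\dist(w,\Omega)$. For $w=\Psi(\zeta)$ we have $g(w)=\log|\zeta|$ and $d(w)\asymp(|\zeta|-1)|\Psi'(\zeta)|$. Also $|\Psi'(\zeta)|\ge1-|\zeta|^{-2}$. Therefore, in the exterior,
\begin{equation}\label{koebe}
g\le C\sqrt d,\qquad d\,|\nabla g|\asymp1-e^{-g}.
\end{equation}

By Theorem~\ref{T1} we can fix $\gamma$ with $B(q)<\gamma<\min(\beta,q/2)$. The functions $(1-z)^\eta$ with small $\eta>0$ show that $B(q)\ge q-1$. Thus $\gamma+1-q>0$. Define the measure $d\mathcal E:=|\nabla g|^\sigma g^{\gamma-1}dA$ on $\{g>0\}$. We claim that for every $T>0$
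\begin{equation}\label{energy}
\mathcal E(\{g<T\})=\int_{1<|\zeta|<e^T}|\Psi'|^q\,|\zeta|^{-\sigma}(\log|\zeta|)^{\gamma-1}dA\le C(T).
\end{equation}
To see this, fix a conformal map $\vartheta$ of $\D$ onto $\{1<|\zeta|<2,\ \Re\zeta>0\}$. After a translation and a multiplication by a factor of modulus comparable to $1$, the function $\Psi\circ\vartheta$ belongs to $\clS(M)$ with an absolute $M$. Since $\gamma>B(q)$, we get $\int_\D|(\Psi\circ\vartheta)'|^q(1-|z|)^{\gamma-1}dA\le C$. By reflection, $|\vartheta'(z)|\asymp1$ and $1-|z|\asymp|\vartheta(z)|-1$ when $|\vartheta(z)|\le3/2$ and $|\arg\vartheta(z)|\le\pi/4$. This bounds the part of the integral over that sector, and three rotated copies cover the rest of $\{1<|\zeta|\le3/2\}$. For $|\zeta|\ge3/2$ the function $|\Psi'|$ is uniformly bounded, and \eqref{energy} follows.

\step{3}{Let $x\in\Omega$, $r:=\dist(x,\partial\Omega)/4$ and $Q:=D(x,r)$. Let $a$ be the mean value over $D(x,2r)$ of $\psi:=3\varepsilon-u_+$. Then, with an absolute constant $K\ge4$,
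\begin{equation}\label{inside}
\int_{Q\cap\{u>0\}}|\nabla u|^\sigma dA\le Cr^q(\varepsilon a)^{\sigma/2},\qquad\omega(D(x,Kr))\ge ca.
\end{equation}}

In $\Omega$ the function $\psi$ is superharmonic, $0<\psi\le3\varepsilon$, and $0\le9\varepsilon^2-u_+^2\le6\varepsilon\psi$. Take a smooth function $\theta\ge0$ supported in $D(x,2r)$, with $\theta=1$ on $Q$ and $|\Delta\theta|\le Cr^{-2}$. Then
\[
2\int_{\{u>0\}}\theta\,|\nabla u|^2dA=\int(u_+^2-9\varepsilon^2)\,\Delta\theta\,dA\le C\varepsilon a,
\]
and H\"older's inequality gives the first estimate.

For $z\in\overline Q$ we have $D(x,2r)\subset D(z,3r)\subset\Omega$, so $\psi(z)\ge4a/9$. By the growth theorem, the Green function $G_\Omega(\cdot,x)$ is bounded on $\partial Q$ by an absolute constant. Hence $\psi\ge ca\,G_\Omega(\cdot,x)$ in $\Omega\setminus Q$. Comparing normal derivatives on $\partial\Omega$, we find that $\omega$ dominates $ca$ times the harmonic measure of $\Omega$ at $x$. By the Beurling projection theorem, the latter gives mass at least $1/2$ to $D(x,Kr)$ if $K$ is large. This proves the second estimate.

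\step{4}{In the same notation, $a\le C\sqrt r$, and
\begin{equation}\label{outside}
r^qa^{\gamma+1-q}\le CL^q\,\mathcal E(D(x,5Kr)),\qquad L:=\log(C/a)\ge1.
\end{equation}}

By \eqref{koebe}, we have $g<T$ on $D(x,5Kr)$, with $T$ absolute. Let $m(\rho):=\max_{|w-x|=\rho}g(w)$. Jensen's formula, \eqref{inside} and \eqref{koebe} give
\[
ca\le m(2Kr)\le m(3Kr)\le C\sqrt r\le C.
\]
So the Lipschitz function $\log m$ increases by at most $L$ on $[2Kr,3Kr]$. Choose an interior point $\rho$ of this interval at which $m$ is differentiable and $m'(\rho)/m(\rho)\le L/r$. Let $w$ be a point where the maximum $m(\rho)$ is attained. At $w$ the tangential derivative of $g$ vanishes and the radial derivative equals $m'(\rho)$. Hence \eqref{koebe} gives $d(w)\ge cr/L$. Moreover, $g(w)\ge ca$.

The disk $W:=D(w,d(w)/2)$ lies in $D(x,5Kr)$. By Harnack's inequality and \eqref{koebe}, $\mathcal E(W)\asymp d(w)^qg(w)^{\gamma+1-q}$. This proves \eqref{outside}.

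\step{5}{Summation.}

Put $\kappa:=q/2-\gamma>0$ and fix $\eta>0$ with $2\eta<\min(\kappa,\beta-\gamma)$. Since $a\le\min(3\varepsilon,C\sqrt r)$, we have $a^\kappa L^q\le C\varepsilon^{\kappa-2\eta}r^{\eta/2}$. So \eqref{inside} and \eqref{outside} yield
\begin{align*}
\int_{Q\cap\{u>0\}}|\nabla u|^\sigma dA&\le C\varepsilon^{\sigma/2}a^\kappa L^q\,\mathcal E(D(x,5Kr))\\
&\le C\varepsilon^{1-\beta}r^{\eta/2}\,\mathcal E(D(x,5Kr)).
\end{align*}
By Vitali's lemma, $\Omega$ is covered by disks $Q$ of this kind for which the disks $D(x,r/5)$ are disjoint. For each $i$, the disks $D(x,5Kr)$ with $2^{-i}\le r<2^{1-i}$ have uniformly bounded overlap. By \eqref{energy}, their total contribution is at most $C\varepsilon^{1-\beta}2^{-i\eta/2}$. Since $r\le e$, summing over $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We may assume $\varepsilon\le1$, because $\Delta(v^2)\ge2|\nabla v|^2$ implies $\int_{|z|<1/2}|\nabla v|^2dA\le C$. Put $\widetilde v:=\max(v,3\log|2z|)$ in $\D$ and $\widetilde v:=3\log|2z|$ for $|z|\ge3/4$. The two definitions agree, and $\widetilde v=v$ for $|z|\le1/2$.

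The function $u(z):=\widetilde v(z/2)/3$ is subharmonic in $\C$ and equals $\log|z|$ near infinity. So it is the logarithmic potential of a probability measure with compact support. Approximate this measure weakly by averages of $n$ point masses lying in a fixed compact set. Their potentials are $u_n=\frac1n\log|P_n|$, with $P_n$ monic of degree $n$. We have $u_n\to u$ and $\nabla u_n\to\nabla u$ in $L^1_{\rm loc}$, and hence almost everywhere along a subsequence. Proposition~\ref{poly} and Fatou's lemma give $\int_{\{0<u<\varepsilon/3\}}|\nabla u|^\sigma dA\le C\varepsilon^{1-\beta}$, which implies \eqref{main}.

Conversely, suppose that \eqref{main} holds for some $\beta$. Testing with $v=(\Re z)_+$ shows that $\beta\ge0$. Let $f\in\clS(M)$. The function $-\log|f^{-1}|$, extended by zero, is subharmonic in $\C\setminus\{0\}$ and is bounded by an absolute constant on $\{|w|\ge1/20\}$. Apply \eqref{main} on finitely many disks covering $\{1/10\le|w|\le M\}$ and change variables. We get $\int_{1-\varepsilon<|z|<1}|f'|^qdA\le C(M)\varepsilon^{1-\beta}$ for $\varepsilon\le1/2$. Hence $B(q)\le\beta$.
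\end{proof}

\section{Evolution families and coefficient estimates}\label{S4}

Fix $\beta$ with $B(1)<\beta<1/4$. For $n\ge1$ let $A_n:=\{e^{-2/n}<|z|<e^{-1/n}\}$. Averaging Cauchy's formula over the radius, we see that every holomorphic function $H=\sum H_jz^j$ in $\D$ satisfies
\begin{equation}\label{cauchy}
|H_n|\le C\int_{A_n}|H'|\,dA.
\end{equation}
If $f$ is univalent in $\D$ and $f(0)=0$, the growth theorem shows that
\begin{equation}\label{growth}
|f|\ge\frac{|f'(0)|}{10}\ \text{ on }A_n,\qquad|z|\ge\frac1{25}\ \text{ whenever }|f(z)|\ge\frac{|f'(0)|}{20}.
\end{equation}

\begin{lemma}\label{local}
Let $f$ be univalent in $\D$, with $f(0)=0$. Let $v$ be continuous and subharmonic in $\D\setminus\{0\}$, with $0\le v(z)\le\log(1/|z|)$. Let $R,b>0$, and suppose that $v\le b$ on $\{|f|>R/2\}$. Then
\[
\int_{A_n\cap\{R\le|f|\le2R,\ v>0\}}|\nabla v|\,|f'|\,dA\le CR\,b^\beta n^{\beta-1}.
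\]
\end{lemma}

\begin{proof}
The function $V:=v\circ f^{-1}$, extended by zero, is subharmonic in $\C\setminus\{0\}$. The left-hand side is at most the integral of $|\nabla V|$ over $\{R\le|w|\le2R,\ 0<V<2/n\}$. Cover the annulus $\{R\le|w|\le2R\}$ by a bounded number of disks of radius $R/4$ centered in it. On the doubled disks $V\le b$. It remains to apply Theorem~\ref{T2} to $V/b$ on each of them, with $q=1$ and $\varepsilon=2/(nb)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
We use Lemma~\ref{local} with $v=\log(1/|z|)$, for which $|\nabla v|\ge1$, and with $R=2^j|f'(0)|/10$, $j\ge0$.

\noindent\textit{Proof of (1).} Take $f:=\varphi-\varphi(0)$. Only the values $R\le2$ occur, and by \eqref{growth} we can take $b=\log25$. Summing over $R$ and using \eqref{cauchy}, we get $|a_n|\le Cn^{\beta-1}$. This is the claim, with $\delta:=1/4-\beta$. The elements of an evolution family are univalent by \cite[Corollary 6.3]{BCD}.

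\noindent\textit{Proof of (2).} An $m$-fold symmetric $f\in\clS$ satisfies $|f(z)|\le(1-|z|)^{-2/m}$. So only the values $R\le Cn^{2/m}$ occur, and by \eqref{growth} we can take $b=CR^{-m/2}$. Since $m\beta/2<1$,
\[
|a_n|\le Cn^{\beta-1}\sum_RR^{1-m\beta/2}\le Cn^{2/m-1}.\qedhere
\]
\end{proof}

For successive coefficients we also need the fact that $f$ cannot be very large at two distant points. The following inequality is due to Goluzin (see \cite[Chapter 4]{Dur}). We recall how it follows from the Loewner equation.

\begin{lemma}\label{gol}
If $f\in\clS$ and $z_1,z_2\in\D\setminus\{0\}$, then
\[
\Bigl|\frac1{f(z_1)}-\frac1{f(z_2)}\Bigr|\ge\Bigl|\frac1{z_1}-\frac1{z_2}\Bigr|\sqrt{(1-|z_1|^2)(1-|z_2|^2)}.
\]
\end{lemma}

\begin{proof}
Let $z_1\ne z_2$. By \cite[Chapter 6]{Pom}, $f=\lim_{t\to\infty}e^t\varphi_{0,t}$, where $w_j(t):=\varphi_{0,t}(z_j)$ solves
\[
\dot w=-w\int_{\partial\D}\frac{1+\kappa w}{1-\kappa w}\,d\mu_t(\kappa)
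\]
for some probability measures $\mu_t$. Put $\alpha_j:=\kappa w_j/(1-\kappa w_j)$. A direct computation gives, for almost every $t$,
\[
\frac{d}{dt}\log\Bigl(e^{-t}\Bigl|\frac1{w_1}-\frac1{w_2}\Bigr|\sqrt{(1-|w_1|^2)(1-|w_2|^2)}\Bigr)=\int_{\partial\D}|\alpha_1-\overline{\alpha_2}|^2d\mu_t\ge0.
\]
Now compare $t=0$ with $t\to\infty$.
\end{proof}

Every odd function in $\clS$ has the form $\sqrt{f(z^2)}$ with $f\in\clS$. So Theorem~\ref{T4} is the case $\lambda=1/2$ of the next result.

\begin{theorem}
Let $1/2\le\lambda<1$, $f\in\clS$ and $(f(z)/z)^\lambda=\sum c_nz^n$. Then
\[
\bigl||c_n|-|c_{n-1}|\bigr|\le C(\lambda)\,n^{\lambda-1},\qquad n\ge1.
\]
This order is attained for $f(z)=z/(1-z^2)$.
\end{theorem}

\begin{proof}
For $f(z)=z/(1-z^2)$ we have $c_{2j+1}=0$ and $c_{2j}\asymp j^{\lambda-1}$, which proves the last assertion. Since $|c_1|\le2$, we may assume $n\ge2$. Put $r:=1-1/n$. A rotation of $f$ does not change the numbers $|c_j|$, so we may also assume that $\max_{|z|=r}|f|$ is attained at $z=r$. Let $f_r(z):=f(rz)/r$. Lemma~\ref{gol}, applied to the points $rz$ and $r$, gives
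\begin{equation}\label{two}
|f_r(z)|^2\,|1-z|^2\,(1-|z|^2)\le4n,\qquad z\in\D.
\end{equation}
In particular,
\begin{equation}\label{twoA}
|f_r(z)|\le\frac{Cn}{|1-z|}\ \text{ on }A_n,\qquad\text{and so}\qquad\int_{A_n}|f_r|^\lambda dA\le Cn^{\lambda-1}.
\end{equation}

To exploit \eqref{two}, we apply Lemma~\ref{local} to functions which vanish near $z=1$. For $0<d\le1$ set
\[
v_d(z):=\Bigl(\log\frac1{|z|}-\frac{d^2}{4}\,\frac{1-|z|^2}{|1-z|^2}\Bigr)_+.
\]
This function is subharmonic in $\D\setminus\{0\}$. We have $1-|z|^2\le2\log(1/|z|)$, and the gradient of the Poisson kernel has length $2/|1-z|^2$. Hence
\[
v_d(z)>0\quad\text{and}\quad|\nabla v_d(z)|\ge1/2\qquad\text{if }|1-z|\ge d.
\]
Let $R\ge1/10$, and suppose that $|f_r(z)|>R/2$ and $v_d(z)>0$. By \eqref{growth}, $\log(1/|z|)\le C(1-|z|^2)$. So the positivity of $v_d(z)$ forces $|1-z|\ge cd$, and then \eqref{two} gives $v_d(z)\le Cn/(Rd)^2$. Lemma~\ref{local} therefore yields
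\[
\int_{E(d,R)}|f_r'|\,dA\le\frac{CR}{n}\Bigl(\frac{n}{Rd}\Bigr)^{2\beta},
\]
where $E(d,R):=\{z\in A_n:d\le|1-z|\le2d,\ R\le|f_r(z)|\le2R\}$.

These sets, with $d=2^{-i}$, $R=2^j/10$ and $i,j\ge0$, cover $A_n$. By \eqref{twoA}, they are empty unless $R\le Cn/d$. Since $2\beta<1/2\le\lambda<1$, we obtain
\begin{align*}
\int_{A_n}|1-z|\,|f_r|^{\lambda-1}|f_r'|\,dA
&\le\frac Cn\sum_dd\sum_{R\le Cn/d}R^\lambda\Bigl(\frac n{Rd}\Bigr)^{2\beta}\\
&\le\frac Cn\sum_dd\Bigl(\frac nd\Bigr)^\lambda\le Cn^{\lambda-1}.
\end{align*}
Together with \eqref{twoA}, this shows that $H(z):=(1-z)(f_r(z)/z)^\lambda$ satisfies $\int_{A_n}|H'|\,dA\le Cn^{\lambda-1}$. The $n$th coefficient of $H$ is $r^{n-1}(rc_n-c_{n-1})$, so $|rc_n-c_{n-1}|\le Cn^{\lambda-1}$ by \eqref{cauchy}. Finally, Cauchy's formula and \eqref{twoA} give $|c_n|\le Cn^\lambda$, that is, $(1-r)|c_n|\le Cn^{\lambda-1}$. The theorem follows.
\end{proof}

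\section{Remarks about polynomials and harmonic measure}\label{S5}

We close with two consequences in which no univalent function appears.

\begin{corollary}
For every $\alpha>B(1)$, and in particular for some $\alpha<1/4$, all polynomials $P$ of degree $n\ge1$ satisfy
\[
\int_\D\frac{|P'|}{1+|P|^2}\,dA\le C(\alpha)\,n^\alpha.
\]
\end{corollary}

\begin{proof}
Fix $\beta$ with $B(1)<\beta<\min(\alpha,1)$. Put $m:=n+1$ and $Q(z):=P(2z)+z^m$. On $\{|z|<1/2\}$ the term $z^m$ and its derivative are bounded by $1$. So it suffices to estimate the integral of $Q^\#:=|Q'|/(1+|Q|^2)$ over this disk. Since $\int_{\{|Q|>m\}}(Q^\#)^2dA=\pi m/(1+m^2)$, the part where $|Q|>m$ contributes $O(1)$.

For every $w\in\C$, Proposition~\ref{poly}, applied to $Q-w$ with $q=1$ and $\varepsilon=1/(3m)$, gives
\[
\int_{\{1<|Q-w|<e^{1/3}\}}|Q'|\,dA\le Cm^\beta.
\]
Integrating against $(1+|w|^2)^{-1}dA(w)$ over $|w|\le m+2$, we get $\int_{\{|Q|\le m\}}Q^\#dA\le Cm^\beta\log m$.
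\end{proof}

\begin{corollary}
Let $E\subset\C$ be any compact set of positive capacity, let $\omega$ be its harmonic measure at infinity, and let $\alpha>1$. The set of points $x\in E$ at which $\omega(D(x,r))=r^{\alpha+o(1)}$ as $r\to0$ has Hausdorff dimension less than $2-1/\alpha$.
\end{corollary}

\begin{proof}
Put $q:=2-2/\alpha$ and $\sigma:=2-q$, and fix $\beta$ with $B(q)<\beta<q^2/4$. Let $g\ge0$ be the Green function with pole at infinity, regarded as a subharmonic function in $\C$. Discarding a polar set, we consider only points $x$ with $g(x)=0$. At such a point, the mean of $g$ over $\partial D(x,r)$ equals $\int_0^r\omega(D(x,\rho))\,d\rho/\rho$. With $Q:=D(x,r)$ and $\Delta(g^2)\ge2|\nabla g|^2$, this gives
\[
\sup_Qg\le r^{\alpha+o(1)},\qquad\int_Q|\nabla g|\,dA\ge r^{1+\alpha+o(1)},\qquad\int_Q|\nabla g|^2dA\le r^{2\alpha+o(1)}.
\]
H\"older's inequality then gives $\int_Q|\nabla g|^\sigma dA\ge r^{q+\alpha\sigma+o(1)}$; the third estimate is needed only when $\sigma<1$.

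Given $\eta>0$, split our set into countably many parts, on each of which these error terms are at most $\eta$ in modulus for all $r$ below a common threshold. Recall that $\nabla g=0$ almost everywhere on $\{g=0\}$. By Theorem~\ref{T2}, applied on a large disk, the number of disjoint disks $Q$ of small radius $r$ centered in one part is at most $Cr^{(\alpha-\eta)(1-\beta)-q-\alpha\sigma-\eta}$. Letting $\eta\to0$, we see that the dimension is at most
\[
q+\alpha(\beta+1-q)<q+\alpha(1-q/2)^2=2-1/\alpha.\qedhere
\]
\end{proof}

\end{document}
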